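\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Ricci flow from spaces with non-isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Ricci flows starting from compact spaces whose singular set has positive dimension and may be stratified to any depth. Suppose that the tangent cones are filled by a smooth, matching family of expanding self-similar solutions. Then a smooth Ricci flow on a closed manifold comes out of the space, has curvature $O(1/t)$, and has these solutions as its blow-up limits. The solutions need not be stable, gradient or K\"ahler, and their curvature need not have a sign. In particular, a flow exists from cone singularities of arbitrary angles along codimension-two submanifolds with normal crossings. One also exists from any two compact Riemannian manifolds glued by an arbitrary diffeomorphism of their boundaries.
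\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem for the Ricci flow $\partial_tg=-2\Ric(g)$ is to decide which singular spaces can serve as initial data. Simon \cite{Si} and Koch and Lamm \cite{KL} treated metrics that are uniformly close to smooth ones. Non-collapsed limits of manifolds with suitable lower curvature bounds can be flowed by approximation; see for instance \cite{BCW}. More generally, one expects each tangent cone to be resolved by an expanding soliton. Gianniotis and Schulze \cite{GS} carried this out for isolated conical singularities with positively curved cones. Lavoyer \cite{La} treated singularities along a closed curve, modelled on the product of a line with one fixed positively curved cone. Both constructions use the stability of positively curved expanders. Recent results on stability and uniqueness under curvature conditions include \cite{CLL,FLS}, while Deruelle, Ozuch and Schulze \cite{DOS} have constructed flows out of cones that are not self-similar.

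More is known when the flow reduces to a scalar equation. On surfaces, Topping and Yin \cite{TY} start the flow from non-atomic measures. The K\"ahler--Ricci flow regularizes positive currents \cite{GZ}, and Chen, Hallgren and Lavoyer \cite{CHL} describe it by expanding solitons near isolated conical singularities. There is also a theory of flows that keep an edge instead of smoothing it \cite{Ve}.

These works leave open the existence problem for general non-isolated singularities. Here the singular set may have any dimension, the cones may have curvature of either sign and vary from point to point, and different strata may meet. This paper shows that the problem reduces to finding self-similar solutions for the cones.

The simplest case is an \emph{edge} along a closed manifold $Y$:
\[
g_0=\gamma+dr^2+r^2k_y+O(r^\epsilon),\qquad y\in Y .
\]
We prove that \emph{any} smooth family of expanding solitons asymptotic to the cones $dr^2+r^2k_y$ gives a Ricci flow on a closed manifold, with $|\Rm|\le C/t$. As $t\to0$ it converges to the singular space, smoothly on the regular part and globally in the Gromov--Hausdorff sense. In codimension two such a family always exists, whatever the cone angles are. We also obtain flows, with no hypothesis about solitons, from two further classes of data:
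\begin{itemize}
\item cone singularities of arbitrary angles along codimension-two submanifolds that cross each other;
\item piecewise smooth metrics with an arbitrarily large jump across a hypersurface.
\end{itemize}
The precise statement is Theorem \ref{concrete}. It follows from Theorem \ref{general}, which allows strata of any depth. Strata of dimension zero are permitted, because they occur where others cross, but our concern is with those of positive dimension.

We do not construct expanders for general cones, and we make no claim of uniqueness. Gromov--Hausdorff convergence is proved only for edges. Our initial metrics have controlled derivatives of all orders along the strata, so we do not claim to contain the theorem of \cite{La} literally.

\subsection{Outline of the ideas}

The linearized flow has a potential of size $1/t$, which is not integrable in time. Alexakis, Chen and Fournodavlos \cite{ACF} met the same difficulty in their study of singular solitons. They kept the most singular linear terms in the unknown of their iteration, and they measured solutions against a large power of a parabolic distance to the singularity. The time derivative of this weight has the same scaling as the potential, and it dominates the potential once the exponent is large. No stability of the background is needed. In exchange, the errors must vanish to high order.

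We use this idea twice. With the weight $t^{-\alpha}$, it turns an approximate flow with error $O(t^\infty)$ into an exact one. With a large power of $(r^2+t)/t$, where $r$ is the distance to a stratum, it shows that the linearized operator on a model soliton is Fredholm. The second use does not require the curvature of the model to decay. This is essential when strata meet.

The Fredholm property lets us improve a crude approximation to infinite order, one stratum at a time. The models may have unstable eigenvalues, and these may move and cross along the stratum. However, each improvement is a linear problem in which the point of the stratum is only a parameter. It can therefore be localized, and near each point we choose a decay rate that avoids the spectrum. This costs an arbitrarily small power of $t$, while each step gains a fixed power.

Section \ref{models} describes the initial data and their models. Section \ref{problem} rewrites the flow on a manifold with corners and states the results. Section \ref{iteration} contains the iteration and the contraction argument. It assumes one linear proposition, which is proved in Section \ref{linear}.

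The manifolds with corners and the Mellin transform argument belong to the framework of Melrose and Mazzeo; see \cite{Ma,ALMP}. Solving to infinite order on a blown-up space-time and then correcting was done for curve networks by Lira, Mazzeo, Pluda and S\'aez \cite{LMPS}. Fournodavlos and Luk \cite{FL} combined high-order approximations with large weights for the Einstein equations. Related linear theory has been developed by Ghosh \cite{Gh}.

\section{Singular metrics and their self-similar models}\label{models}

Throughout, $0<\epsilon\le1$. A function is \emph{rapidly decreasing} if it and all its derivatives, including those in any parameters, decay faster than every power. This is required locally uniformly in the parameters.

\subsection{Edges}

Let $\bar Z$ be a compact connected $n$-manifold with boundary $B$ and interior $Z^{\rm reg}$. Let $r\in[0,1)$ be a collar coordinate. Let $B\to Y$ be a fibre bundle whose fibres are connected and of positive dimension. Fix a metric $\gamma$ on $Y$ and a smooth family of metrics $k_y$ on the fibres. We write $y$ and $\theta$ for local coordinates on the base and the fibre.

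\begin{definition}\label{edge}
A metric $g_0$ on $Z^{\rm reg}$ is an \emph{edge metric} if, in local trivializations,
\[
g_0=\gamma+dr^2+r^2k_y+O(r^\epsilon).
\]
This means that the coefficients of the error in the coframe $dy,\,dr,\,r\,d\theta$ are $O(r^\epsilon)$, and remain so after applying any product of $r\partial_r,\partial_y,\partial_\theta$.
\end{definition}

A change of trivialization alters the leading term by $O(r)$, so the definition does not depend on it. The metric completion is $Z=Z^{\rm reg}\cup Y$.

\begin{definition}\label{filling}
A \emph{filling} is a bundle $\mathcal N\to Y$ with connected fibres, obtained by attaching $[1,\infty)_\rho\times B$ to a compact bundle with boundary $B$. Its fibres carry metrics $G_y$ and vector fields $W_y$, smooth in $y$, such that
\begin{equation}\label{soliton}
2\Ric(G_y)+G_y=\Lie_{W_y}G_y .
\end{equation}
For $\rho\ge1$ we require $W_y=\frac12\rho\partial_\rho$ and $G_y=d\rho^2+\rho^2k_y+O(\rho^{-\epsilon})$. The error is measured in the coframe $d\rho,\,\rho\,d\theta$, with all derivatives by $\rho\partial_\rho,\partial_y,\partial_\theta$.
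\end{definition}

The two-dimensional expanders are well known \cite{GHMS}. We need their dependence on the angle. Let $C_\beta=d\rho^2+\beta^2\rho^2d\phi^2$ be the cone of angle $2\pi\beta$ on $\R^2$.

\begin{lemma}\label{twod}
There are $O(2)$-invariant solutions $(G_\beta,W_\beta)$ of \eqref{soliton} on $\R^2$, smooth in $\beta\in(0,\infty)$, such that $W_\beta=\frac12\rho\partial_\rho$ for $\rho\ge1$ and $G_\beta-C_\beta$ is rapidly decreasing.
\end{lemma}

\begin{proof}
For $G=ds^2+a(s)^2d\phi^2$ and $W=\frac{a}{2\beta}\partial_s$ we have $\Ric=-\frac{a''}{a}G$ and $\Lie_WG=\frac{a'}{\beta}G$. Thus \eqref{soliton} becomes $a''=\frac a2(1-a'/\beta)$. The solution with $a(0)=0$ and $a'(0)=1$ is odd, so $G$ is smooth at the origin. It satisfies
\[
\beta-a'=(\beta-1)\exp\Big(-\frac1{2\beta}\int_0^sa\Big).
\]
Hence $a'$ lies between $1$ and $\beta$, the solution is global, and $a'\to\beta$ at a Gaussian rate. Differentiating this identity and using Gronwall's inequality shows that $a-\beta(s+s_0)$ is rapidly decreasing, for a smooth function $s_0(\beta)$.

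Define $\rho$ by $\rho'/\rho=\beta/a$ and $\rho/s\to1$. Then $W=\frac12\rho\partial_\rho$, and $\rho-s-s_0$ is rapidly decreasing. Finally, modify $\rho$ on $\{\rho<1\}$, smoothly in $\beta$, so that it is an increasing function which is a constant multiple of $s$ near $0$.
\end{proof}

\begin{remark}\label{examples}
If the fibres of $B$ are circles, parametrize them proportionally to arc length. The structure group is then $O(2)$, so Lemma \ref{twod} gives a filling for every edge metric of codimension two.

In higher codimension, any single expander with the asymptotics of Definition \ref{filling} fills the edges with a product link bundle and the corresponding constant cone. For example, Bamler and Chen \cite{BC} prove that every smooth cone over $S^3$ with non-negative scalar curvature has such an expander on $\R^4$.
\end{remark}

\subsection{Crossings}

Let $M$ be a closed manifold, let $S_1,\dots,S_q$ be closed submanifolds of codimension two, and let $\beta_1,\dots,\beta_q>0$.

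\begin{definition}\label{crossing}
A metric $g_0$ on $M\setminus\bigcup S_j$ has \emph{crossing cone singularities} if $M$ is covered by charts $((w_j)_{j\in I},y)$, with $w_j\in\R^2$, that have the following properties.
\begin{itemize}
\item $S_j=\{w_j=0\}$ for $j\in I$, and the other $S_j$ miss the chart.
\item The coefficients of $g_0$ are smooth functions of $y$ and of the polar coordinates of the $w_j$, and are positive definite, up to and including $|w_j|=0$.
\item At $|w_j|=0$, the metric $g_0$ is the sum of $C_{\beta_j}(w_j)$ and a metric in the remaining variables that does not depend on $\arg w_j$.
\end{itemize}
\end{definition}

At a point of $S_j$, the differential of a transition map is block diagonal and acts on $w_j$ by an element of $O(2)$. Indeed, away from the other $S_i$ it is an isometry between two products of a cone with a Euclidean space, and it preserves their axes. The general case follows by continuity. The models will be products of the solitons of Lemma \ref{twod} with a Euclidean factor.

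\subsection{Jumps}

Take two compact Riemannian manifolds with boundary and any diffeomorphism between their boundaries. Glue them using their Gaussian collars. The result is a closed manifold $M$ with a hypersurface $\Sigma$ and a \emph{jump metric} $g_0$. Near $\Sigma$ we have $g_0=dx^2+\gamma_x$, where $\gamma_x$ is smooth up to $x=0$ from each side and has unrelated limits $\gamma_\pm$. Write
\[
\gamma_\pm=\gamma_*(e^{\pm A}\cdot,\cdot),
\]
where $\gamma_*$ is a smooth metric on $\Sigma$ and $A$ is a smooth $\gamma_*$-symmetric endomorphism.

The model is now a translation-invariant expander that is not a product. Expanders with such symmetry were studied by Lott \cite{Lo}.

\begin{lemma}\label{jumpode}
For each symmetric matrix $A$ there are a function $f(z)$ and a curve $u(z)$ of multiples of $A$, smooth in $(z,A)$ and equivariant under orthogonal conjugation, such that
\begin{equation}\label{jumpeq}
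u''+fu'=0,\qquad f'=\tfrac12-|u'|^2 .
\end{equation}
As $z\to\pm\infty$, both $2u\mp A$ and $f-z/2\pm c(A)$ are rapidly decreasing, for a smooth function $c$.
\end{lemma}

\begin{proof}
Let $\Theta$ be symmetric with $\mu=|\Theta|^2<\frac12$. Put $u=\Theta\int_0^zq$, where
\[
q'=-fq,\qquad f'=\tfrac12-\mu q^2,\qquad q(0)=1,\quad f(0)=0 .
\]
Then $q$ is even, $f$ is odd, $0<q\le1$ and $f'\ge\frac12-\mu$. So $q=\exp(-\int_0^zf)$ has Gaussian decay, and by Gronwall's inequality so do its derivatives in $z$ and $\mu$. The first integral $f^2=\log(1/q)-\mu(1-q^2)$ gives
\[
\Lambda(\mu):=\int_0^\infty q\,dz=\int_0^1\frac{dq}{\sqrt{\log(1/q)-\mu(1-q^2)}} .
\]
This function is smooth, positive and increasing, and it tends to $\infty$ as $\mu\to\frac12$. Hence $\Theta\mapsto2\Lambda(|\Theta|^2)\Theta$ is a diffeomorphism onto the space of symmetric matrices. Take $\Theta$ to be the preimage of $A$.
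\end{proof}

\section{The existence problem}\label{problem}

\subsection{Resolved space-times: a transformed equation}

We blow up space-time along each stratum at $t=0$, so that each family of models becomes a boundary face. The following is the usual notion of a manifold with fibred corners \cite{ALMP}, together with a time function.

\begin{definition}\label{resolved}
A \emph{resolved space-time} is an $(n+1)$-manifold with corners $\X$ with the following structure.
\begin{enumerate}
\item[(a)] The boundary is a union of compact embedded hypersurfaces $H_0,\dots,H_d$, called faces, with defining functions $x_0,\dots,x_d$. The product $\tau=x_0\cdots x_d$ is a proper map to an interval $[0,\tau_0)$.
\item[(b)] Each face is a fibre bundle $\pi_j:H_j\to Y_j$ of manifolds with corners, and $\pi_0$ is the identity. If $l>j$, then $x_l$ is constant on the fibres of $\pi_j$.
\item[(c)] Near a point lying on exactly $H_{j_1},\dots,H_{j_p}$, with $j_1>\dots>j_p$, there are coordinates
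\[
(y_1,\xi_1,y_2,\xi_2,\dots,y_p,\xi_p,z).
\]
Here $y_a$ and $z$ are possibly empty lists, $\xi_a$ is a positive multiple of $x_{j_a}$, and $\tau=\xi_1\cdots\xi_p$. The map $\pi_{j_a}$ is the projection onto the coordinates preceding $\xi_a$.
\end{enumerate}
\end{definition}

The interior $Z^{\rm reg}$ of $H_0$ is the regular part of the initial space. The interiors of the other $Y_j$ are the singular strata, with larger indices for deeper strata. By (c), the boundary of a fibre of $\pi_j$ lies in the faces $H_i$ with $i<j$, and the boundary of $Y_j$ corresponds to those with $i>j$.

We put $t=\tau^2$. We work in a neighbourhood of $\{\tau=0\}$, which we shrink freely. The positive level sets $M_t$ of $t$ are then closed manifolds.

Let $\V_b$ be the space of smooth vector fields tangent to all faces, called b-fields. Let $\V_e\subset\V_b$ consist of those tangent to the fibres of every $\pi_j$. Let $\V\subset\V_e$ consist of those that annihilate $\tau$. All three are Lie algebras.

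In a chart as in (c), put $\kappa_a=\xi_a\cdots\xi_p$. A b-field belongs to $\V_e$ exactly when its $y_a$ and $\xi_a$ components are divisible by $\kappa_a$ for each $a$. Therefore $\V$ has the basis
\begin{equation}\label{basis}
\kappa_a\partial_{y_a}\ \ (a\le p),\qquad
\kappa_{a+1}(\xi_a\partial_{\xi_a}-\xi_{a+1}\partial_{\xi_{a+1}})\ \ (a<p),\qquad \partial_z,
\end{equation}
and adding $\xi_p\partial_{\xi_p}$ gives a basis of $\V_e$. So $\V$ is the space of sections of a bundle $E$ of rank $n$, which equals $TM_t$ for $t>0$. With $r_a=\xi_1\cdots\xi_a$, the basis \eqref{basis} is orthonormal for $t^{-1}$ times the iterated cone metric
\[
dy_1^2+dr_1^2+r_1^2dy_2^2+\dots+dr_{p-1}^2+r_{p-1}^2dy_p^2+\tau^2dz^2 .
\]

A \emph{pair} $(m,D)$ consists of a metric $m$ on $E$, positive definite up to the boundary, and a combination $D$ of fields in $\V_e$ with $Dt=t$. The flow of $D$ identifies the slices $M_t$ with one closed manifold $M$, and then $D=t\partial_t$. The metrics $g=tm$ satisfy
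\begin{equation}\label{error}
\partial_tg+2\Ric(g)=\Lie_Dm+m+2\Ric(m)=:\E(m,D).
\end{equation}
The brackets of the basis fields are smooth combinations of them. By the Koszul formula, the components of $\E$ are therefore smooth functions of the point of $\X$, the components of $m$ and $D$, and their derivatives along $\V_e$.

\subsection{The weighted spaces and the main results}

Let $\A$ be the space of functions $u$, smooth for $\tau>0$, such that $V_1\cdots V_ku$ is bounded for all $k\ge0$ and $V_i\in\V_b$. Let $\A_\epsilon$ consist of those $u\in\A$ for which
\[
\xi_a\partial_{\xi_a}u\in\xi_a^\epsilon\A\quad\text{for all }a
\]
in the charts (c). This condition does not depend on the chart, since a change of chart alters $\xi_a\partial_{\xi_a}$ by an element of $\xi_a\V_b$. Sections of bundles belong to these spaces if their components in smooth frames do.

The space $\A_\epsilon$ is an algebra. It contains $C^\infty(\X)$ and $\tau^\epsilon\A$, and it is preserved by $\V_b$ and by composition with smooth functions. Integrating in $\xi_a$ shows that each $u\in\A_\epsilon$ extends continuously to $\X$, and that
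\begin{equation}\label{freeze}
u-u|_{H_j}\in x_j^\epsilon\A\quad\text{in a collar of }H_j .
\end{equation}
Since $\min_jx_j\le\tau^{1/(d+1)}$, it follows that
\begin{equation}\label{vanish}
u\in\A_\epsilon,\quad u|_{\tau=0}=0\quad\Longrightarrow\quad u\in\tau^{\epsilon/(d+1)}\A .
\end{equation}

Let $(m,D)$ be a pair of class $\A_\epsilon$. Let $y_0$ be an interior point of $Y_j$, let $k=\dim Y_j$, and let $N$ be the interior of the fibre over $y_0$. Near $N$ use coordinates $(y,\tau,z)$ with $z\in N$, and substitute
\begin{equation}\label{rescale}
y=y_0+\lambda y',\qquad\tau=\lambda\tau'.
\end{equation}
The fields $\tau\partial_y,\tau\partial_\tau,\partial_z$ keep their form. By \eqref{freeze}, as $\lambda\to0$ the pair converges locally smoothly to a pair on $\R^k\times N\times(0,\infty)$, whose coefficients are those of $(m,D)$ at $(y_0,0,z)$. We call it the \emph{model} at $y_0$. It is invariant under translations of $\R^k$ and under parabolic scaling.

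The tensor $\E(m,D)$ has class $\A_\epsilon$ and converges to the tensor $\E$ of the model. So $\E(m,D)$ vanishes on $\{\tau=0\}$ exactly when every model is a Ricci flow. On $H_0$ this is automatic, because there the model is a constant metric with a drift by translations. The restriction of $tm$ to $Z^{\rm reg}$ is a smooth metric $g_0$, which we call the initial metric.

\begin{theorem}\label{general}
Let $(m,D)$ be a pair of class $\A_\epsilon$ on a resolved space-time, all of whose models are Ricci flows. Then there are $\delta,T>0$ and a pair $(m',D')$ such that
\[
m'-m\in\tau^\delta\A,\qquad D'-D\in\tau^\delta\A,\qquad\E(m',D')=0\quad\text{for }0<t\le T .
\]
The resulting Ricci flow $g(t)$, $0<t\le T$, on the closed manifold $M$ has the following properties.
\begin{enumerate}
\item[(i)] $|\nabla^k\Rm|\le C_kt^{-1-k/2}$ for all $k\ge0$.
\item[(ii)] There is an open embedding $\iota:Z^{\rm reg}\to M$ such that $\iota^*g(t)\to g_0$ locally smoothly as $t\to0$.
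\item[(iii)] At each point of each stratum, the rescaled flows $\lambda^{-2}g(\lambda^2t)$ converge as $\lambda\to0$ to the given model, in the pointed Cheeger--Gromov sense.
\end{enumerate}
\end{theorem}

Thus the data are an initial metric and a family of self-similar solutions over each stratum, which agree at the corners of $\X$. Nothing is assumed about their spectra. For the metrics of Section \ref{models} we can construct these data.

\begin{theorem}\label{concrete}
In each of the following cases there is a Ricci flow $g(t)$, $0<t\le T$, on a closed manifold $M$, with initial metric $g_0$ and with properties {\rm(i)--(iii)}.
\begin{enumerate}
\item[(A)] $g_0$ is an edge metric with a filling; in particular, $g_0$ may be any edge metric of codimension two. The model at $y\in Y$ is the product of $\R^{\dim Y}$ with the soliton $G_y$. Moreover $(M,g(t))\to Z$ in the Gromov--Hausdorff sense.
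\item[(B)] $g_0$ has crossing cone singularities, with arbitrary angles.
\item[(C)] $g_0$ is a jump metric.
\end{enumerate}
In case {\rm(A)}, $M$ is obtained by attaching the compact part of the filling to $\bar Z$. In cases {\rm(B)} and {\rm(C)}, $M$ is the given manifold, and there are diffeomorphisms $\phi_t$ such that the metrics $\phi_t^*g(t)$ are uniformly equivalent to a fixed smooth metric and converge to $g_0$ locally smoothly off the singular set.
\end{theorem}

\subsection{Theorem \ref{concrete} follows from Theorem \ref{general}}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,2]$ and equals $1$ on $[3,\infty)$.

\medskip\noindent\emph{Case} (A). For small $\tau>0$, glue the inner region $\{\tau\rho<1\}\subset\mathcal N\times\R_\tau$ to the outer region $\{r>\tau\}\subset Z^{\rm reg}\times\R_\tau$ by $r=\tau\rho$. It is understood that the first contains the compact part of $\mathcal N$ and the second contains the complement of the collar. Add the boundary $\tau=0$ to both. Add also the corner, with coordinates $(y,r,\theta,\tau/r)$.

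This gives a resolved space-time with $H_0=\bar Z$. The face $H_1\to Y$ is the fibrewise compactification of $\mathcal N$. Near the corner $x_1=r$ and $x_0=\tau/r=1/\rho$, and $E$ is spanned by $\tau\partial_y,\tau\partial_r,\frac\tau r\partial_\theta$.

Let $D=t\partial_t$ in the outer region and $D=t\partial_t-W$ in the inner region. These agree on the overlap. Choose a connection on $\mathcal N\to Y$ that is pulled back from $B$ for $\rho\ge1$. Use it to regard $G$ and $g_C=\gamma+dr^2+r^2k$ as tensors on the total spaces. Put
\[
tm=\gamma+tG+\chi(\rho)(g_0-g_C)\qquad\text{for }r\le\tfrac12 .
\]
On $\frac12\le r\le\frac34$ interpolate to $g_0$ by a cutoff in $r$, and put $tm=g_0$ elsewhere.

Near the corner, $g_0-g_C$ lies in $x_1^\epsilon\A$ and does not depend on $x_0$. The tensor $\gamma+tG-g_C$ lies in $x_0^\epsilon\A$, and at fixed $x_0$ it depends on $r$ only through the smooth $O(r)$ terms of the connection. So $m\in\A_\epsilon$. The initial metric is $g_0$. The model at $y$ is
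\[
m=t^{-1}\gamma_y+G_y,\qquad D=t\partial_t-W_y,
\]
which is a Ricci flow by \eqref{soliton}. So Theorem \ref{general} applies.

It remains to prove Gromov--Hausdorff convergence. Give $M_t$ the metric $tm'$, and put $M_0=Z$. For $\eta\ge3\tau$ let $K_\eta\subset M_t$ be the region $r\le\eta$, including the compact part of the filling. The formula for $m$ and the bound $m'-m=O(\tau^\delta)$ give $c>0$ such that the following hold, uniformly in $t\ge0$:
\begin{itemize}
\item the projection $K_\eta\to Y$ is $(1+C\eta^c)$-Lipschitz;
\item its fibres, and those of $\{r=\eta\}\to Y$, have diameter at most $C\eta$;
\item curves in $Y$ lift to $\{r=\eta\}$ with their length multiplied by at most $1+C\eta^c$.
\end{itemize}

Consider a minimizing curve between two points of $\{r\ge\eta\}$. Its length is bounded, so at most $C\eta^{-1/2}$ of its maximal subarcs in $K_{\sqrt\eta}$ meet $K_\eta$. In each of these, replace the part between the first and last points of $K_\eta$ by a curve in $\{r=\eta\}$, using the three properties above. The total length increases by at most $C(\eta^{c/2}+\eta^{1/2})$.

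Hence $\{r\ge\eta\}$, with its intrinsic distance, is Gromov--Hausdorff close to $M_t$, with an error that tends to $0$ with $\eta$ uniformly in $t$. For fixed $\eta$, the metrics on this set converge to $g_0$. This proves the convergence.

\medskip\noindent\emph{Case} (B). For non-empty $I\subset\{1,\dots,q\}$ put $S_I=\bigcap_{j\in I}S_j$. Let $\X$ be obtained from $M\times[0,\tau_0)$ by spherically blowing up the sets $S_I\times\{0\}$, in order of decreasing $|I|$. The face $H_I$ fibres over $S_I$ with its deeper intersections blown up. The face $H_\emptyset$ is the lift of $\{\tau=0\}$. Number the faces in order of increasing $|I|$.

The faces through a boundary point correspond to a chain $I_1\supsetneq\dots\supsetneq I_p$. Put
\[
r_0=1,\qquad r_a=|(w_j)_{j\in I_a\setminus I_{a+1}}|\quad(0<a<p),\qquad r_p=\tau .
\]
A chart as in Definition \ref{resolved}(c) is given by
\begin{itemize}
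\item $\xi_a=r_a/r_{a-1}$ and $z=(w_j/\tau)_{j\in I_p}$;
\item $y_1$, the coordinates along $S_{I_1}$;
\item $y_{a+1}$, coordinates for the unit vector $(w_j/r_a)_{j\in I_a\setminus I_{a+1}}$.
\end{itemize}
No component $w_j/r_a$ of this unit vector vanishes in the chart, since otherwise the point would lie on a further face. Hence each $w_j/\tau$ is a smooth map into the radial compactification of $\R^2$, and $E$ is spanned by $\tau\partial_w,\tau\partial_y$.

To obtain defining functions, choose smooth functions $\varrho_j\ge0$ on $M$ that vanish exactly on $S_j$, with non-degenerate normal Hessian. Define $x_J$ by
\[
\prod_{J\supseteq I}x_J=\ell_I:=\Big(t+\sum_{j\in I}\varrho_j\Big)^{1/2}\qquad\text{for all }I\subset\{1,\dots,q\}.
\]
In the chart above, $\ell_I$ is a positive multiple of the product of those $\xi_a$ with $I\subset I_a$. So $x_J$ is a defining function of $H_J$, and $\prod_Jx_J=\tau$. If $J\not\subset I$, then $x_J$ is a product of powers of functions $\ell_K$ with $K\not\subset I$, and these are constant on the fibres of $H_I$. This verifies (b).

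In a chart of Definition \ref{crossing}, put $\hat g=g_0-\sum_jC_{\beta_j}(w_j)$ and $z_j=w_j/\tau$. Let $\Pi_j$ be the operation of setting $|w_j|=0$ in the coefficients of a tensor. Then $\Pi_j\hat g$ does not depend on $\arg w_j$. Define
\begin{align*}
tm&=\sum_jtG_{\beta_j}(z_j)+\prod_j\big[\chi(|z_j|)+(1-\chi(|z_j|))\Pi_j\big]\hat g,\\
D&=t\partial_t+\sum_j\big(\tfrac12z_j\cdot\partial_{z_j}-W_{\beta_j}(z_j)\big),
\end{align*}
where $\partial_t$ is taken at fixed $(w,y)$. Both are smooth on $\X$. The model on $H_J$ is the product of the solitons $G_{\beta_j}$, $j\in J$, with the Euclidean metric that $g_0$ induces on the tangent space of $S_J$.

By the observation after Definition \ref{crossing}, the boundary values of $(m,D)$ do not depend on the chart. Patching with a partition of unity on $M$ therefore gives a pair to which Theorem \ref{general} applies.

\medskip\noindent\emph{Case} (C). Let $\X$ be the blow-up of $M\times[0,\tau_0)$ along $\Sigma\times\{0\}$, and put $z=x/\tau$. Take $u,f$ from Lemma \ref{jumpode} at each point of $\Sigma$, and let $v=f-\tr u'$. Near $\Sigma$ put
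\[
tm=dx^2+\gamma_*(e^{2u(z)}\cdot,\cdot)+\chi(|z|)(\gamma_x-\gamma_\pm),\qquad
D=t\partial_t|_z-v\,\partial_z ,
\]
where $\pm$ is the sign of $x$. Since $D=t\partial_t|_x-(v-z/2)\tau\partial_x$, this pair is smooth on $\X$. Interpolate to $(t^{-1}g_0,t\partial_t)$ by a cutoff in $x$.

In an eigenbasis of $A$, the model is $m=dz^2+t^{-1}\sum_ie^{2u_i}dy_i^2$. Its Ricci tensor is diagonal, with eigenvalues $-\tr u''-|u'|^2$ and $-u_i''-u_i'\tr u'$. So $\E$ is diagonal, with eigenvalues
\[
1-2f'-2|u'|^2\qquad\text{and}\qquad-2(u_i''+fu_i').
\]
These vanish by \eqref{jumpeq}, and Theorem \ref{general} applies.

In cases (B) and (C), $M_t=M$ and $E$ is spanned by $\tau$ times the smooth vector fields of $M$. So $tm'$ is uniformly equivalent to a fixed smooth metric. It differs from $g(t)$ by a diffeomorphism, which gives the last assertion. \qed

\section{The iteration and the contraction mapping}\label{iteration}

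\subsection{The iteration scheme}

Fix a pair $(m,D)$. For a small symmetric tensor $h$, let
\[
B(h)^k=(m+h)^{ij}\big(\Gamma(m+h)-\Gamma(m)\big)^k_{ij}
\]
be the DeTurck field on the slices. The standard computation \cite[Lemma 2.1]{Sh} gives
\begin{equation}\label{expand}
\mathcal F(h):=\E(m+h,D-B(h))=\E(m,D)+Ph+Q(h),
\end{equation}
where
\begin{align*}
Ph&=\Lie_Dh+h-\Delta_Lh,\\
Q(h)&=\big(m^{ij}-(m+h)^{ij}\big)\nabla_i\nabla_jh+\nabla h*\nabla h+\Rm*h*h .
\end{align*}
Here $\nabla$, $\Rm$ and the Lichnerowicz Laplacian $\Delta_L$ are those of $m$. The symbol $*$ denotes contractions involving $m$ and $(m+h)^{-1}$.

For a face $H_j$, write
\[
\sigma=x_0\cdots x_{j-1},\qquad\omega=x_{j+1}\cdots x_d,\qquad
\A_j^{a,b}=\bigcap_{k\ge0}\sigma^kx_j^a\omega^b\A .
\]
Elements of $\A_j^{a,b}$ vanish to infinite order at the faces preceding $H_j$. The linear step of the iteration is the following.

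\begin{proposition}\label{step}
Let $(m,D)$ be a pair of class $\A_\epsilon$. Let $0<a'<a$ and $b\ge0$. For every $F\in\A_j^{a,b}$ there is $h\in\A_j^{a',b}$ such that $Ph-F\in\A_j^{a'+\epsilon,b}$.
\end{proposition}

We prove it in Section \ref{linear}. First we use it to solve the equation to infinite order.

\begin{proposition}\label{formal}
Under the hypotheses of Theorem \ref{general}, there are $\delta>0$ and a pair $(\hat m,\hat D)$, differing from $(m,D)$ by terms in $\tau^\delta\A$, such that $\E(\hat m,\hat D)\in\tau^k\A$ for every $k$.
\end{proposition}

\begin{proof}
By \eqref{vanish}, after decreasing $\epsilon$ we have $\E(m,D)\in\tau^\epsilon\A=\A_0^{\epsilon,\epsilon}$. We treat the faces in increasing order. Suppose that the current pair has class $\A_\epsilon$ and that $\E(m,D)\in\A_j^{\epsilon,\epsilon}$.

Since $Q$ is at least quadratic, for $a\ge\epsilon/2$ we have
\begin{equation}\label{quad}
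h\in\A_j^{\epsilon/2,\epsilon},\quad h'\in\A_j^{a,\epsilon}
\quad\Longrightarrow\quad Q(h+h')-Q(h)\in\A_j^{a+\epsilon/2,\epsilon}.
\end{equation}
Put $a_k=\epsilon+k\epsilon/4$. We construct $h_k\in\A_j^{a_k-\epsilon/4,\epsilon}$ such that
\[
F_k:=\mathcal F(h_0+\dots+h_{k-1})\in\A_j^{a_k,\epsilon}.
\]
For $k=0$ the last condition is our assumption. Given $F_k$, Proposition \ref{step} provides $h_k$ with $Ph_k+F_k\in\A_j^{a_k+3\epsilon/4,\epsilon}$. Then \eqref{expand} and \eqref{quad} give $F_{k+1}\in\A_j^{a_k+\epsilon/4,\epsilon}$, as required.

To sum the corrections, fix a cutoff $\varphi\in C_c^\infty(\R)$ equal to $1$ near $0$. The functions $\varphi(x_j/\lambda)$ are bounded in $\A$ uniformly in $\lambda$. So $\varphi(x_j/\lambda)h_k\to0$ in $\A_j^{a_k-\epsilon/2,\epsilon}$ as $\lambda\to0$. Choose $\lambda_k\le2^{-k}$ so that its seminorms in this space with at most $k$ derivatives and at most $k$ powers of $\sigma$ are at most $2^{-k}$. Then
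\[
h=\sum_k\varphi(x_j/\lambda_k)h_k
\qquad\text{satisfies}\qquad
h-\sum_{i<k}h_i\in\A_j^{a_k-\epsilon/2,\epsilon}\quad\text{for all }k\ge0 .
\]
By \eqref{expand} and \eqref{quad}, $\mathcal F(h)\in\A_j^{a,\epsilon}$ for every $a$. If $j<d$, this says that $\mathcal F(h)\in\A_{j+1}^{\epsilon,\epsilon}$.

Both $h$ and $B(h)$ lie in $\tau^{\epsilon/2}\A$. So the new pair $(m+h,D-B(h))$ satisfies the inductive hypothesis at $H_{j+1}$, with $\epsilon/2$ in place of $\epsilon$. After the face $H_d$, the error vanishes to infinite order at every face.
\end{proof}

\subsection{The contraction mapping}

This is the first use of the large exponent of \cite{ACF}. All the critical linear terms are kept in $P$.

\begin{proposition}\label{contraction}
Let $(m,D)$ be a pair of class $\A_\epsilon$ with $\E(m,D)\in\tau^k\A$ for every $k$. Then there is a tensor $h$, lying in $\tau^k\A$ for every $k$, such that $\mathcal F(h)=0$ for small $t>0$.
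\end{proposition}

\begin{proof}
Use the flow of $D$ to identify $\{0<t\le T\}$ with $M\times(-\infty,\log T]$, with time $s=\log t$ and $D=\partial_s$. The curvature of $m(s)$, the tensor $\partial_sm$, and all their covariant and time derivatives are uniformly bounded, since their components lie in $\A$.

We take parabolic H\"older norms on cylinders of a small fixed size ending at time $s$, after pulling back by the exponential map of $m(s)$. Interior Schauder estimates hold on these cylinders with uniform constants. Let $\|h\|_{2,\alpha}$ be the supremum, over all cylinders, of $e^{-\alpha s}$ times the $C^{2,1/2}$ norm. Define $\|F\|_{0,\alpha}$ in the same way with the $C^{0,1/2}$ norm.

The operator $P$ is $\partial_s-\Delta$ plus a bounded term of order zero. So there is a constant $A$ such that, whenever $Ph=F$,
\begin{equation}\label{maxp}
\frac{d}{ds}\max_M|h|\le A\max_M|h|+\max_M|F|
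\end{equation}
in the sense of Dini derivatives. Let $\alpha\ge A+1$ and $\|F\|_{0,\alpha}<\infty$. By \eqref{maxp}, the solution of $Ph=F$ that vanishes at a time $s_0$ satisfies $|h|\le e^{\alpha s}\|F\|_{0,\alpha}$. Let $s_0\to-\infty$ and use the Schauder estimates. We obtain a solution $h=P^{-1}F$ with
\begin{equation}\label{inverse}
\|P^{-1}F\|_{2,\alpha}\le C_\alpha\|F\|_{0,\alpha},
\end{equation}
where $C_\alpha$ does not depend on $T$. By \eqref{maxp}, it is the only solution that is $O(e^{(A+1)s})$.

Fix $\alpha=A+1$. For small $T$ and for $h,h'$ in the unit ball of $\|\cdot\|_{2,\alpha}$,
\[
\|Q(h)-Q(h')\|_{0,\alpha}\le CT^\alpha\|h-h'\|_{2,\alpha}.
\]
Also $\|\E\|_{0,\alpha}\to0$ as $T\to0$. Hence $h\mapsto-P^{-1}(\E+Q(h))$ is a contraction of the unit ball for small $T$. Its fixed point solves $\mathcal F(h)=0$.

Now $\|\E+Q(h)\|_{0,2\alpha}<\infty$. By \eqref{inverse} and uniqueness, $\|h\|_{2,2\alpha}<\infty$. Repeating this shows that $h=O(t^k)$ for every $k$.

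The principal part of the equation is the scalar operator $\partial_s-(m+h)^{ij}\nabla_i\nabla_j$. Schauder estimates therefore bound all space and time derivatives of $h$ uniformly. By interpolation they are all $O(t^k)$ for every $k$. Finally, $\tau\V_b\subset\V_e$, and each field in $\V_e$ is a combination of $D$ and fields in $\V$ with coefficients in $\A$. So $h\in\tau^k\A$ for every $k$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

Apply Proposition \ref{contraction} to the pair given by Proposition \ref{formal}. This yields $(m',D')$, and \eqref{error} shows that $g=tm'$ is a Ricci flow.

The components of $\nabla^k\Rm(m')$ lie in $\A$, which proves (i). The corrections lie in $\tau^\delta\A$, so they tend to zero locally smoothly under the rescaling \eqref{rescale}. Thus $(m',D')$ has the same models as $(m,D)$, which proves (iii).

Near a point of $Z^{\rm reg}$ use coordinates $(y,\tau)$. There
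\[
D'=\tfrac12\tau\partial_\tau+\tau b^i\partial_{y^i},
\]
where $b$ and all its $y$-derivatives are continuous up to $\tau=0$. The integral curves of $D'$ solve $dy/d\tau=2b(y,\tau)$. So a unique curve issues from each point of $Z^{\rm reg}$, and the flow map tends to the identity locally smoothly as $\tau\to0$. Each curve continues to $t=T$, because the slices are compact.

Let $\iota(p)\in M_T=M$ be the endpoint of the curve issuing from $p$. Then $\iota$ is an injective local diffeomorphism. In the coordinates $y$, the coefficients of $tm'$ converge locally smoothly to those of $g_0$. This proves (ii). \qed

\section{The linear step: Proof of Proposition \ref{step}}\label{linear}

\subsection{Reduction to the fibres}

Fix $y_0\in Y_j$, possibly a boundary point. Let $\bar N=\pi_j^{-1}(y_0)$ and let $N$ be its interior. By local triviality and a collar of $H_j$, a neighbourhood of $\bar N$ has the form
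\[
U\times\bar N\times[0,x_*),
\]
with $U$ a small chart of $Y_j$ and with points written $(y,z,x)$. We identify the bundle $S^2E^*$ with the pull-back of its restriction to $\bar N$. On that restriction we fix a smooth metric and a compatible connection, which we now denote by $\nabla$.

Let $\sigma_0=\sigma|_{\bar N}$. The ratio $\sigma/\sigma_0$ is smooth and positive, so we may take $x=x_j\sigma/\sigma_0$ as the collar coordinate. Put
\[
s=\log(t/\omega^2)=2\log(x\sigma_0).
\]
In the coordinates $(y,z,s)$, the module $\V_b$ is generated by $\partial_s$, the b-fields of $\bar N$, and the b-fields of $U$.

Using local orthonormal frames and a partition of unity, choose sections $e_i$ of $E$ of class $\A_\epsilon$ with $m^{-1}=\sum_ie_i\otimes e_i$. The restrictions
\[
V_i=e_i|_{H_j},\qquad W=-D|_{H_j}
\]
are tangent to the fibres. We regard them as fields on $\bar N$ depending on $y$, and write $\nabla_i=\nabla_{V_i}$.

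\begin{lemma}\label{reduce}
In these coordinates $P=\partial_s-L_y+x^\epsilon P'$. Here $P'$ is a second-order operator in b-fields with coefficients in $\A$, and
\[
L_y=\sum_i\nabla_i\nabla_i+\sum_ib_i\nabla_i+\nabla_W+c
\]
for some endomorphisms $b_i,c$. The coefficients of $L_y$ and all their b-derivatives in $(y,z)$ are continuous on $U\times\bar N$. Moreover:
\begin{enumerate}
\item[(1)] if $V$ is a b-field on $\bar N$, then $\sigma V$ is a combination of the $V_i$ with bounded coefficients;
\item[(2)] $V_i\log\sigma=O(\sigma)$ and $W\log\sigma=-\frac12+O(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V\in\V_e$. The function $V\log x_l$ is smooth. By Definition \ref{resolved}(b), it vanishes on $H_i$ for every $i<l$. Therefore
\begin{equation}\label{logs}
V\log\omega\in x_jC^\infty,\qquad V\log\sigma-V\log\tau\in\sigma C^\infty .
\end{equation}
The second relation proves (2).

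The first relation gives $Vs=2V\log\tau$ on $H_j$. The components of $V$ along the b-fields of $U$ vanish on $H_j$, because $V$ is tangent to the fibres. Together with \eqref{freeze}, this gives
\[
e_i=V_i,\qquad D=\partial_s-W
\]
modulo $x^\epsilon$ times combinations of b-fields with coefficients in $\A$. Now
\[
P=\nabla_D-\sum_i\nabla_{e_i}\nabla_{e_i}-\sum_i\tilde b_i\nabla_{e_i}-\tilde c
\]
with $\tilde b_i,\tilde c\in\A_\epsilon$. Applying \eqref{freeze} to these coefficients gives the stated form of $P$.

For (1), take a chart in which $H_j=\{\xi_a=0\}$. There $\sigma$ is a positive multiple of $\kappa_{a+1}$, where $\kappa_{p+1}=1$. The non-zero restrictions to $H_j$ of the fields \eqref{basis} are $\partial_z$ and, if $a<p$,
\[
-\kappa_{a+1}\xi_{a+1}\partial_{\xi_{a+1}},\qquad
\kappa_l\partial_{y_l}\ \ (l>a),\qquad
\kappa_{l+1}(\xi_l\partial_{\xi_l}-\xi_{l+1}\partial_{\xi_{l+1}})\ \ (a<l<p).
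\]
Each $\kappa_l$ with $l>a$ divides $\kappa_{a+1}$. So the span of these fields contains $\kappa_{a+1}$ times every b-field of the fibre.
\end{proof}

By (1), $L_y$ is elliptic on $N$. The case where $\bar N$ is a point, as it is for $j=0$, is included in everything that follows.

\subsection{The weighted energy estimate}

This is the second use of a large exponent. Let $d\mu$ be a smooth positive density on $\bar N$ divided by $\sigma_0$. With respect to it, $V_i$ and $W$ have bounded divergence. For complex-valued sections let $L^2_\alpha$ be the space with norm
\[
\|u\|_\alpha^2=\int_N|u|^2\sigma^{-2\alpha}\,d\mu .
\]
Here $\sigma$ is restricted to the fibre over $y$. For fixed $\alpha$ these norms are uniformly equivalent as $y$ varies.

\begin{lemma}\label{energy}
There is $\alpha_0$ with the following property. For each $\alpha\ge\alpha_0$ there is a function $\chi_\alpha\ge0$ in $C_c^\infty(N)$ such that
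\begin{equation}\label{garding}
\frac12\sum_i\|\nabla_iu\|_\alpha^2+\|u\|_\alpha^2\le\Re\langle(\chi_\alpha-L_y)u,u\rangle_\alpha
\end{equation}
for all $y\in U$ and all $u\in L^2_\alpha$ with $L_yu\in L^2_\alpha$.
\end{lemma}

\begin{proof}
Suppose first that $u$ has compact support. Integration by parts and Lemma \ref{reduce}(2) give
\begin{align*}
-\Re\langle\nabla_i\nabla_iu,u\rangle_\alpha
&=\|\nabla_iu\|_\alpha^2+\Re\big\langle\nabla_iu,(\operatorname{div}V_i-2\alpha V_i\log\sigma)u\big\rangle_\alpha\\
&\ge\tfrac34\|\nabla_iu\|_\alpha^2-C\int(1+\alpha^2\sigma^2)|u|^2\sigma^{-2\alpha}d\mu,\\
-\Re\langle\nabla_Wu,u\rangle_\alpha
&=\tfrac12\int(\operatorname{div}W-2\alpha W\log\sigma)|u|^2\sigma^{-2\alpha}d\mu\\
&\ge\int\big(\tfrac\alpha2-C-C\alpha\sigma\big)|u|^2\sigma^{-2\alpha}d\mu .
\end{align*}
The terms containing $b_i$ and $c$ are estimated by Young's inequality. Altogether,
\[
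-\Re\langle L_yu,u\rangle_\alpha\ge\frac12\sum_i\|\nabla_iu\|_\alpha^2
+\int\Big(\frac\alpha2-C_1-C_1\alpha^2\sigma^2\Big)|u|^2\sigma^{-2\alpha}d\mu,
\]
where $C_1$ does not depend on $\alpha$ or $y$. Take $\alpha_0=2C_1+4$. For $\alpha\ge\alpha_0$ the bracket is at least $1$ outside a compact subset of $N$. Choose $\chi_\alpha$ large on that subset.

A general $u$ lies in $H^2_{\rm loc}$. Let $\varphi_R$ be a cutoff in $\log\sigma$, equal to $1$ where $\sigma\ge e^{-R}$ and to $0$ where $\sigma\le e^{-R-1}$, with uniformly bounded b-derivatives. The terms in $\Re\langle[L_y,\varphi_R]u,\varphi_Ru\rangle_\alpha$ that contain derivatives of $u$ are multiples of $V_i|u|^2$. After one integration by parts, this expression is therefore bounded by
\[
C_\alpha\int_{\{\sigma\le e^{-R}\}}|u|^2\sigma^{-2\alpha}d\mu ,
\]
which tends to $0$. Apply \eqref{garding} to $\varphi_Ru$ and let $R\to\infty$.
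\end{proof}

Let $\chi\ge\chi_\alpha$ be a function in $C_c^\infty(N)$, and let $\Re\zeta>-1$. Then
\[
R_0(\zeta)=(\zeta-L_y+\chi)^{-1}
\]
exists on $L^2_\alpha$ and has norm at most $(1+\Re\zeta)^{-1}$. Indeed, \eqref{garding} gives uniqueness and the bound. For existence, solve Dirichlet problems on an exhaustion of $N$ by the Lax--Milgram theorem and take a weak limit.

Being a resolvent, $R_0$ is holomorphic in $\zeta$. It maps into $H^1_{\rm loc}$ by \eqref{garding} and Lemma \ref{reduce}(1), so $\chi R_0$ is compact. Since
\begin{equation}\label{fredholm}
(\zeta-L_y)R_0(\zeta)=1-\chi R_0(\zeta),
\end{equation}
the operator $\zeta-L_y$ on its maximal domain is invertible whenever it is injective.

\subsection{A line that avoids the spectrum}

Let $\mathcal S$ be the Fr\'echet space of sections on $N$ all of whose b-derivatives are $O(\sigma^k)$ for every $k$.

\begin{lemma}\label{resolvent}
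Every non-empty open interval in $(0,\infty)$ contains a number $\lambda$ with the following property. There is a neighbourhood $U'$ of $y_0$ such that
\[
R_y(\zeta)=(\zeta-L_y)^{-1}:\mathcal S\to\mathcal S
\]
is defined for $y\in U'$ and $\Re\zeta=\lambda$, and is smooth in $y$ in the interior of $U'$. If $V$ is a product of b-fields on $U'$, then each seminorm of $(VR_y(\zeta))F$ is bounded by a power of $1+|\zeta|$ times a seminorm of $F$, uniformly in $y$.
\end{lemma}

\begin{proof}
We first work in $L^2_{\alpha_0}$, with $\chi=\chi_{\alpha_0}$. The right side of \eqref{fredholm} is invertible for large real $\zeta$. By the analytic Fredholm theorem \cite[Theorem VI.14]{RS}, $\zeta-L_{y_0}$ is invertible for all $\zeta$ in $\{\Re\zeta>-1\}$ outside a discrete set. Choose $\lambda$ in the given interval so that it is not the real part of a point of that set.

We claim that
\begin{equation}\label{uniform}
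\|u\|_{\alpha_0}\le C\|(\zeta-L_y)u\|_{\alpha_0}
\end{equation}
for $\Re\zeta=\lambda$ and $y$ near $y_0$. If not, there are $y_i\to y_0$, points $\zeta_i$ on this line, and sections $u_i$ with
\[
\|u_i\|_{\alpha_0}=1,\qquad\|(\zeta_i-L_{y_i})u_i\|_{\alpha_0}\to0 .
\]
By \eqref{garding}, the $u_i$ are bounded in $H^1_{\rm loc}$, and $\langle\chi u_i,u_i\rangle_{\alpha_0}\ge1-o(1)$. So a subsequence converges in $L^2_{\rm loc}$ to some non-zero $u\in L^2_{\alpha_0}$.

Suppose that $|\zeta_i|\to\infty$ along this subsequence. Dividing the equation by $\zeta_i$ and pairing with test sections gives $u=0$. Otherwise we may assume that $\zeta_i\to\zeta$, and then $(\zeta-L_{y_0})u=0$. Both alternatives are impossible. This proves \eqref{uniform}, and hence $R_y(\zeta)$ exists on $L^2_{\alpha_0}$ and is uniformly bounded.

Now let $F\in\mathcal S$, $u=R_y(\zeta)F$ and $\alpha>\alpha_0$. With $\chi'=\chi_{\alpha_0}+\chi_\alpha$ we have
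\[
(\zeta-L_y+\chi')u=F+\chi'u\in L^2_\alpha .
\]
This equation has a solution in $L^2_\alpha$, and at most one in $L^2_{\alpha_0}$. So $u\in L^2_\alpha$, and \eqref{uniform} gives $\|u\|_\alpha\le C_\alpha\|F\|_\alpha$.

Use the logarithms of the boundary coordinates as coordinates on $N$. In them, the coefficients of $L_y$ are bounded with all their derivatives. By Lemma \ref{reduce}(1), the ellipticity constant is at least $c\sigma^2$. The constants in the interior $H^k$ estimates depend polynomially on the inverse of the ellipticity constant. Moving $\zeta u$ to the right side and iterating, we bound each b-derivative of $u$ with the loss of a power of $\sigma^{-1}$ and a power of $1+|\zeta|$. Since $\alpha$ is arbitrary, the first loss is harmless. This proves the bounds on $\mathcal S$ when no $y$-derivatives are taken.

Finally, $R_y-R_{y'}=R_y(L_y-L_{y'})R_{y'}$. So $R_y$ is differentiable in the interior of $U'$, and for a b-field $V$ on $U'$ we have $VR_y=R_y(VL_y)R_y$. All b-derivatives of $L_y$ in $y$ act on $\mathcal S$ with uniform bounds. The remaining estimates follow by induction.
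\end{proof}

\subsection{Conclusion of the proof}

For each $y_0\in Y_j$, apply Lemma \ref{resolvent} to the interval $(a'/2,a/2)$. Finitely many of the resulting sets $U'\times\bar N\times[0,x_*/2)$ cover $H_j$. The part of $F$ supported away from $H_j$ already lies in $\A_j^{a'+\epsilon,b}$. By linearity and a partition of unity, we may therefore assume that $F$ is compactly supported in one of these sets.

Let $\omega_0(y)$ be the product of the boundary coordinates of $U'$, so that $\omega/\omega_0$ is smooth and positive. Recall that $x=e^{s/2}/\sigma_0$. Extended by zero, $F$ is a function of $(y,s)$ with values in $\mathcal S$, and it vanishes for large $s$. All its derivatives by $\partial_s$ and by b-fields on $U'$ are $O(e^{as/2}\omega_0^b)$ in $\mathcal S$.

Since $\lambda<a/2$, the transform
\[
\hat F(y,\zeta)=\int_\R e^{-\zeta s}F(y,s)\,ds
\]
converges on the line $\Re\zeta=\lambda$. Integration by parts shows that it is $O(\omega_0^b(1+|\zeta|)^{-k})$ in $\mathcal S$ for every $k$, and so are its b-derivatives in $y$. Define
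\[
\tilde h(y,s)=\Re\frac1{2\pi i}\int_{\Re\zeta=\lambda}e^{\zeta s}R_y(\zeta)\hat F(y,\zeta)\,d\zeta .
\]
By Lemma \ref{resolvent} and Fourier inversion, $(\partial_s-L_y)\tilde h=F$. All derivatives of $\tilde h$ by $\partial_s$ and by b-fields on $U'$ are $O(e^{\lambda s}\omega_0^b)$ in $\mathcal S$. Its support lies over a compact subset of $U'$.

Let $\varphi(x)$ be a cutoff supported in $[0,x_*)$ and equal to $1$ on $[0,x_*/2]$. Put $h=\varphi\tilde h$. Since $e^{\lambda s}=(x\sigma_0)^{2\lambda}$ and $2\lambda>a'$, we have $h\in\A_j^{a',b}$. By Lemma \ref{reduce},
\[
Ph-F=x^\epsilon P'h+[\partial_s-L_y,\varphi]\,\tilde h .
\]
The first term lies in $\A_j^{a'+\epsilon,b}$. The second is supported away from $H_j$ and lies in $\sigma^k\omega^b\A$ for every $k$, so it belongs to the same space. This proves Proposition \ref{step}, and with it Theorems \ref{general} and \ref{concrete}. \qed

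\end{document}
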